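\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\noi}{\noindent}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\dl}{\delta}
\newcommand{\Gdl}{\mathcal{G}_{\dl}}
\newcommand{\Qdl}{\mathcal{Q}_{\dl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\kappa}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\ld}{\lambda}
\newcommand{\ta}{\theta}
\newcommand{\ft}{\widehat}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
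\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Id}{\textup{Id}}
\newcommand{\sgn}{\textup{sgn}}

\begin{document}
\baselineskip=14pt

\title[Sharp well-posedness and deep-water limit of ILW]
{Sharp well-posedness and deep-water limit of the intermediate long wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the regularity threshold for the intermediate long wave equation (ILW) on the real line and on the circle. We prove that ILW is globally well-posed in $H^s$ for $s>-\frac12$ and in the endpoint space $H^{-\frac12,\sqrt{\log}}$, and that its solutions converge in these spaces to those of the Benjamin-Ono equation (BO) in the deep-water limit. Both statements fail in $H^{-\frac12}$, and with any smaller power of the logarithm. On the real line, the previously known range for ILW was $s\ge0$, and the endpoint results are new even for BO. The main tool is a stability estimate for the forced BO equation, obtained by comparing the propagators of its Lax pair.
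\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{SEC:1}

We consider real-valued solutions to the intermediate long wave equation (ILW):
\begin{align}
\begin{cases}
\dt u-\Gdl\dx^2u=\dx(u^2)\\
u|_{t=0}=u_0,
\end{cases}
\qquad (t,x)\in\R\times\M,
\label{ILW}
\end{align}
on $\M=\R$ or $\T=\R/(2\pi\Z)$, where $\Gdl$ is the Fourier multiplier with symbol
\[
-i\Big(\coth(\dl\xi)-\frac1{\dl\xi}\Big).
\]
This equation goes back to \cite{J,KKD} and describes long internal waves in a two-layer fluid of depth $\dl>0$; see \cite[Chapter 3]{KS}. As $\dl\to\infty$, the operator $\Gdl$ tends to the Hilbert transform $\HH$, with symbol $-i\,\sgn(\xi)$, and \eqref{ILW} formally becomes the Benjamin-Ono equation (BO):
\begin{align}
\dt u-\HH\dx^2u=\dx(u^2).
\label{BO}
\end{align}
We regard \eqref{BO} as the case $\dl=\infty$ of \eqref{ILW}. For $0<\dl\le\infty$, each $u_0\in H^\infty(\M)$ generates a unique global smooth solution \cite{ABFS}, which we denote by $\Phi_\dl(u_0)$.

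Chapouto, Li, Oh, and Pilod \cite{CLOP} proved that ILW is globally well-posed in $H^s(\M)$ for $s\ge0$, and that it converges to BO in these spaces. Our goal is to find the optimal range for both statements. To describe the endpoint, define $H^{s,\g}(\M)$ by the norm
\[
\|f\|_{H^{s,\g}}=\big\|\jb{\xi}^s\log^\g(2+|\xi|)\ft f(\xi)\big\|_{L^2_\xi},
\]
and set $X=H^{-\frac12,\frac12}(\M)$. This is the space called $H^{-\frac12,\sqrt{\log}}$ in \cite{GT}. We work in the spaces
\begin{align}
\X=H^s(\M),\ \ -\tfrac12<s<0,\qquad\text{or}\qquad \X=H^{-\frac12,\g}(\M),\ \ \g\ge\tfrac12,
\label{adm}
\end{align}
of which $X$ is the largest. The space $C(\R;\X)$ carries the topology of uniform convergence on bounded time intervals.

Our first result concerns well-posedness.

\begin{theorem}\label{THM:1}
Let $\M=\R$ or $\T$, let $0<\dl\le\infty$, and let $\X$ be as in \eqref{adm}. Then \eqref{ILW} is globally well-posed in $\X$. Namely, $\Phi_\dl$ extends uniquely from $H^\infty(\M)$ to a continuous map from $\X$ to $C(\R;\X)$. Moreover, every orbit is bounded in $\X$.
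\end{theorem}

Let us review what was known. Below the classical range $s>\frac32$ of \cite{ABFS}, well-posedness of ILW was obtained in $H^{\frac12}(\M)$ by Molinet and Vento \cite{MV}, locally in $H^s(\R)$, $s>\frac14$, by Molinet, Pilod, and Vento \cite{MPV}, in $L^2(\R)$ by Ifrim and Saut \cite{IS}, and in $L^2(\M)$ in \cite{CLOP}. Chapouto, Forlano, Li, Oh, and Pilod \cite{CFLOP} proved a priori bounds for $-\frac12<s<0$ and ill-posedness for $s<-\frac12$. Harrop-Griffiths, Killip, and Vi\c{s}an \cite{HKV} made the bounds uniform in time and proved equicontinuity of orbits. On the circle, Gassot and Laurens \cite{GL} established well-posedness and the deep-water limit for $s>-\frac12$. Their proof uses the Birkhoff coordinates of the periodic BO equation, and so does not apply on the line. To our knowledge, the range $-\frac12\le s<0$ on $\R$ and the endpoint $s=-\frac12$ on $\T$ have remained open.

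For BO, well-posedness for $s>-\frac12$ is due to G\'erard, Kappeler, and Topalov \cite{GKT} on $\T$, and to Killip, Laurens, and Vi\c{s}an \cite{KLV} on $\R$ and $\T$. G\'erard and Topalov \cite{GT} proved well-posedness of the periodic BO equation in $X$ and raised the corresponding question on the line. The case $\dl=\infty$ of Theorem \ref{THM:1} provides this result.

Our second result is the deep-water limit in the same spaces, together with its rate.

\begin{theorem}\label{THM:2}
Let $\M=\R$ or $\T$ and let $\X$ be as in \eqref{adm}. If $u_{0,\dl}\to u_0$ in $\X$ as $\dl\to\infty$, then $\Phi_\dl(u_{0,\dl})\to\Phi_\infty(u_0)$ in $C(\R;\X)$. Moreover, given $u_0\in X$ and $T>0$, the solutions $u_\dl=\Phi_\dl(u_0)$ and $u=\Phi_\infty(u_0)$ satisfy
\begin{align}
\sup_{|t|\le T}\big\|u_\dl(t)-u(t)+\dl^{-1}t\,\dx u(t)\big\|_{H^{-3}}\le C(u_0,T)\,\dl^{-2},\qquad \dl\ge1.
\label{rate}
\end{align}
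\end{theorem}

The deep-water limit was previously known for $s>\frac32$ \cite{ABFS}, for $s>\frac12$ \cite{Li}, for $s\ge0$ \cite{CLOP}, and, on the circle, for $s>-\frac12$ \cite{GL}. By \eqref{rate}, the rate of convergence in $H^{-3}$ is exactly $\dl^{-1}$ unless $u_0$ is constant.

Our last result shows that the range \eqref{adm} cannot be enlarged.

\begin{theorem}\label{THM:3}
Let $\M=\R$ or $\T$. There is a sequence $\{\phi_N\}_{N\ge2}\subset H^\infty(\M)$, bounded in $X$ and with $\|\ft\phi_N\|_{L^\infty}\to0$, such that
\begin{align}
\liminf_{N\to\infty}\ \inf_{\dl_0\le\dl\le\infty}\|\Phi_\dl(\phi_N)\|_{L^1([0,T];H^\sigma)}>0
\label{ill}
\end{align}
for any $\dl_0>0$, $T>0$, and $\sigma\in\R$. In particular, both the well-posedness in Theorem \ref{THM:1} and the convergence in Theorem \ref{THM:2} fail in $H^s(\M)$ for $s\le-\frac12$, and in $H^{-\frac12,\g}(\M)$ for $\g<\frac12$.
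\end{theorem}

Together with \cite{CLOP}, these theorems show that, in either geometry, \emph{ILW is well-posed in $H^s$ and converges to BO in $H^s$ if and only if $s>-\frac12$, and the same holds in $H^{-\frac12,\g}$ if and only if $\g\ge\frac12$.} For the periodic BO equation, ill-posedness at $s=-\frac12$ was proved in \cite{GKT}; see also \cite{GT}. Our data are Poisson kernels modeled on the example in \cite{GKT}, but the argument is different and does not use Birkhoff coordinates.

We now describe the strategy. As in \cite{IS,CLOP}, after a translation we write ILW as the forced BO equation
\begin{align}
\dt v-\HH\dx^2v=\dx(v^2)+f,
\label{FBO}
\end{align}
where $f$ is a smoothing operator applied to $v$. The main step, Proposition \ref{PROP:stab}, shows that a solution to \eqref{FBO}, measured in a weak norm, is a Lipschitz function of $f$, measured in a strong norm. The constant depends on the solutions only at the level of $X$. The smoothing property compensates for the loss of derivatives, so Gronwall's inequality controls the difference of two ILW solutions in the weak norm. Equicontinuity then gives convergence in $\X$, following the scheme of Killip and Vi\c{s}an \cite{KV}. The equicontinuity comes from the conservation law in \cite{HKV}, which is our only use of the integrability of ILW itself.

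The stability estimate is inspired by G\'erard's explicit formula for BO \cite{G}. After conjugation by the propagator of the Lax pair, the position operator $x$ and the Lax operator $L$ formally obey Newton's equations
\[
\dot x=-2L,\qquad \dot L=f(x).
\]
For $f=0$, they can be integrated, and this gives the explicit formula. For smooth $f$, there is no formula, but the vector field is Lipschitz. We therefore compare two solutions by composing one propagator with the inverse of the other, and we estimate how far the resulting unitary operator is from commuting with $x$ and from intertwining the two Lax operators. This may be viewed as an operator analogue of Dobrushin's coupling argument for the Vlasov equation \cite{D}.

\begin{remark}\rm
(i) The nonlinearity is not defined as a distribution at negative regularity. As in \cite{GKT,KLV,GL}, our solutions are the unique limits of smooth solutions. By continuity, they agree with those in \cite{CLOP,GL,KLV} whenever both are defined.

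\smallskip\noi
(ii) The data $\phi_N$ tend to $0$ in the norm $\|w^{\frac12}\ft f\,\|_{L^2}$ for every bounded weight with $w(\xi)=o(|\xi|^{-1}\log|\xi|)$ as $|\xi|\to\infty$. Hence, the weight defining $X$ cannot be weakened by any factor tending to zero.

\smallskip\noi
(iii) Our constants degenerate as $\dl\to0$, and we do not address the shallow-water limit. See \cite{CLOZ} for that problem in $L^2$.
\end{remark}

\section{Notations, function spaces, and preliminary estimates}\label{SEC:2}

We write $A\les B$ if $A\le CB$ for a constant $C$, and $A\sim B$ if $A\les B\les A$. We set $\jb{\xi}=(1+\xi^2)^{\frac12}$ and $D=-i\dx$, and primes on functions denote $x$-derivatives. We abbreviate $L^p([0,T];H^s)$ and $C([0,T];H^s)$ to $L^p_TH^s$ and $C_TH^s$. Since \eqref{ILW} is invariant under $(t,x)\mapsto(-t,-x)$, we only treat positive times.

Let $\ft\M=\R$ or $\Z$ be the dual group of $\M$. Integrals over $\ft\M=\Z$ are understood as sums. We use the unitary Fourier transform $\ft f(\xi)=(2\pi)^{-\frac12}\int_\M e^{-ix\xi}f(x)dx$ and the inner product $\jb{f,g}=\int_\M f\bar g\,dx$. The sharp projectors onto $\{|\xi|\le M\}$ and $\{|\xi|>M\}$ are denoted by $\PP_{\le M}$ and $\PP_{>M}$.

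Let $\Pi$ be the projector onto $\{\xi\ge0\}$. We write $a_+=\Pi a$ and $a_-=a-a_+$, and we denote by $H^s_+$ the range of $\Pi$ on complex-valued $H^s$, with $L^2_+=H^0_+$. The Toeplitz operator with symbol $a$ is $T_a\psi=\Pi(a\psi)$, acting on $L^2_+$. We have
\begin{align}
[\dx,T_a]=T_{a'},\qquad T_aT_{b_+}=T_{ab_+},\qquad T_{a_-}T_b=T_{a_-b}.
\label{T1}
\end{align}
For $\xi\in\ft\M$ with $\xi\ge0$, let $S_\xi$ be multiplication by $e^{ix\xi}$ on $L^2_+$, and let $\Pi_\xi$ be the projector onto the frequencies in $[0,\xi)$. Then
\begin{align}
S_\xi^*S_\xi=\Id,\qquad S_\xi S_\xi^*=\Id-\Pi_\xi,\qquad S_\xi^*T_aS_\xi=T_a,\qquad S_\xi^*DS_\xi=D+\xi,
\label{S1}
\end{align}
and
\begin{align}
\sqrt{2\pi}\,T_a=\int_{\xi\ge0}\ft a(\xi)S_\xi\,d\xi+\int_{\xi>0}\ft a(-\xi)S^*_\xi\,d\xi.
\label{S2}
\end{align}
The operators $S_\xi$ and $S_\xi^*$ have norm $O(\jb{\xi}^{\frac12})$ on $H^{\pm\frac12}_+$, and $S_\xi^*$ is a contraction on $H^{\frac12}_+$.

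Let $\Qdl$ be the multiplier with symbol $2|\xi|(e^{2\dl|\xi|}-1)^{-1}$, and set $\mathcal Q_\infty=0$. Then $\Gdl\dx^2=\HH\dx^2-\dl^{-1}\dx+\Qdl\dx$. Hence,
\begin{align}
v(t,x)=\Psi_\dl(u_0)(t,x):=\Phi_\dl(u_0)(t,x+\dl^{-1}t)
\label{gal}
\end{align}
solves \eqref{FBO} with $f=\Qdl\dx v$. The following smoothing property is as in \cite{IS,CLOP}.

\begin{lemma}\label{LEM:smooth}
Let $\sigma\in\R$ and $0<\dl_0\le\dl\le\infty$. Then $\|\Qdl\dx g\|_{H^4}\le C(\sigma,\dl_0)\,\dl^{-2}\|g\|_{H^\sigma}$.
\end{lemma}

\begin{proof}
The symbol of $\Qdl\dx$ has modulus $\dl^{-2}p(\dl\xi)$, where $p(\xi)=2\xi^2(e^{2|\xi|}-1)^{-1}$ is bounded and decays exponentially. Moreover, $\jb{\xi}\le\max(1,\dl_0^{-1})\jb{\dl\xi}$.
\end{proof}

For $\kk\ge1$, define
\[
A_\kk(g)=\int_{\ft\M}F_\kk(\xi)|\ft g(\xi)|^2d\xi,\qquad F_\kk(\xi)=\frac{\log(2+|\xi|/\kk)}{\kk+|\xi|}.
\]
For fixed $\kk$, we have $A_\kk(g)\sim_\kk\|g\|_X^2$. As $\kk\to\infty$, the weight $F_\kk$ decreases to $0$ pointwise. The next bound is well known; see \cite{Tal,GT}.

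\begin{lemma}\label{LEM:toep}
There is $C_1>0$ such that, for any $\kk\ge1$,
\[
\big\|(D+\kk)^{-\frac12}T_a(D+\kk)^{-\frac12}\big\|^2_{L^2_+\to L^2_+}\le C_1A_\kk(a).
\]
In particular, $\|T_a\|_{H^{1/2}_+\to H^{-1/2}_+}\les\|a\|_X$.
\end{lemma}

\begin{proof}
The square of the Hilbert-Schmidt norm of this operator is
\[
\frac1{2\pi}\int_{\ft\M}|\ft a(\xi)|^2\int_{\eta\ge0}\frac{d\eta}{(\eta+\kk)(\eta+|\xi|+\kk)}\,d\xi,
\]
and the inner integral (or sum) is $O(F_\kk(\xi))$.
\end{proof}

Finally, we recall a result of Harrop-Griffiths, Killip, and Vi\c{s}an.

\begin{proposition}[{\cite[Lemma 2.4 and Proposition 4.1]{HKV}}]\label{PROP:HKV}
There are $c_0,C_0>0$ with the following property. Let $0<\dl\le\infty$ and $\kk\ge\max(1,\dl^{-1})$. If $u$ is a smooth solution to \eqref{ILW} with $A_\kk(u(0))\le c_0$, then
\begin{align}
A_\kk(u(t))\le C_0A_\kk(u(0))\qquad\text{for all }t\in\R.
\label{HKV}
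\end{align}
\end{proposition}

Let us explain the translation from \cite{HKV}, where the unknown is $-u$ and the circle is rescaled to have length one. Let $R_0$ be the multiplier with symbol $(\xi+\frac1{2\dl}(e^{-2\dl\xi}-1)+\kk)^{-1}$. It is shown there that if the squared Hilbert-Schmidt norm of $\sqrt{R_0}\,u(t)\sqrt{R_0}$ is initially less than $\frac1{36}$, then it stays comparable to its initial value for all times. It is also shown that this quantity equals $\int F|\ft u(t)|^2d\xi$, where
\[
F(\xi)\sim\Big(\frac{\dl\xi^2}{1+\dl|\xi|}+\kk\Big)^{-1}\bigg(\sqrt{\frac{1+\dl\kk}{\dl\kk}}+\log\Big(1+\frac{\dl|\xi|}{1+\dl\kk}\Big)\bigg).
\]
For $\dl\kk\ge1$, we have $F\sim F_\kk$, which gives \eqref{HKV} for finite $\dl$. The case $\dl=\infty$ follows from the deep-water limit in $L^2$ \cite[Theorem 1.2]{CLOP}; see also \cite{Tal}.

\section{Lax pair and a stability estimate}\label{SEC:3}

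In this section, a smooth solution to \eqref{FBO} means a real-valued solution $v\in C^1([0,T];H^\infty)$, with $f\in C([0,T];H^\infty)$. All operator identities are understood on $H^\infty_+$.

\subsection{Lax pair}

We use the Lax pair for BO \cite{BK,N} in the form adopted in \cite{Wu,KLV}:
\begin{align}
\begin{split}
L&=D+T_v,\\
B&=iD^2+i(DT_v+T_vD)-iT_{|D|v}\\
&=-i\dx^2+2\dx T_v-2T_{v_+'}=-i\dx^2+2T_v\dx+2T_{v_-'}.
\end{split}
\label{Lax0}
\end{align}
The operator $L$ is self-adjoint with domain $H^1_+$, and $B$ is skew-symmetric.

\begin{lemma}\label{LEM:Lax}
A smooth solution to \eqref{FBO} satisfies
\begin{align}
\dt L=[B,L]+T_f\qquad\text{and}\qquad \dt v_+=Bv_++f_+.
\label{Lax1}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{T1}, the parts of $[B,L]$ that are linear and quadratic in $v$ are
\begin{align*}
[-i\dx^2,T_v]+[2\dx T_v-2T_{v_+'},-i\dx]&=iT_{v''}-2iT_{v_+''}=T_{\HH v''},\\
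[2\dx T_v-2T_{v_+'},T_v]&=2T_{v_-'}T_v+2T_vT_{v_+'}=T_{(v^2)'}.
\end{align*}
This gives the first identity. The second follows from
\[
Bv_+=-iv_+''+\dx\Pi(v_+^2+2v_-v_+)=\Pi\big(\HH v''+(v^2)'\big).\qedhere
\]
\end{proof}

For $h\ge0$, set
\[
B^h=B+2ihL+ih^2.
\]
This operator is skew-symmetric, and $[D^k,B^h]$ has order $k$ by \eqref{T1}. Hence, by Galerkin approximation and the usual energy estimates, the equation $\dt\psi=B^h\psi$ is well-posed in each $H^k_+$. We denote its propagator by $U^h(t,t')$, and we write $U=U^0$. It is unitary on $L^2_+$ and preserves $H^\infty_+$. Since $[B^h,L]=[B,L]$, it follows from \eqref{Lax1} that any smooth solution to $\dt\psi=B^h\psi$ satisfies
\begin{align}
\frac d{dt}\jb{L\psi,\psi}=\jb{T_f\psi,\psi}.
\label{Lax2}
\end{align}

\begin{lemma}\label{LEM:U}
Let $\kk\ge1$ and $R>0$. Suppose that
\begin{align}
\sup_{0\le t\le T}C_1A_\kk(v(t))\le\tfrac14\qquad\text{and}\qquad\|f\|_{L^1_TH^4}\le R.
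\label{hyp}
\end{align}
Then $U^h(t,t')$ is bounded on $H^{\frac12}_+$ and on $H^{-\frac12}_+$ by a constant $C(\kk,R)$, uniformly in $h\ge0$ and $t,t'\in[0,T]$.
\end{lemma}

\begin{proof}
By Lemma \ref{LEM:toep}, we have $\frac12(D+\kk)\le L+\kk\le\frac32(D+\kk)$. The bound on $H^{\frac12}_+$ then follows from \eqref{Lax2} and the conservation of $\|\psi\|_{L^2}$. The bound on $H^{-\frac12}_+$ follows by duality, since $U^h(t,t')^*=U^h(t',t)$.
\end{proof}

Next, we commute $B$ with a shift. The following lemma is a version, with finite step $h$, of the commutator identities behind the explicit formula in \cite{G}. On $\T$, we take $h=1$ and set $\ta(h)=0$. On $\R$, we allow $0<h\le1$ and set $\ta(h)=h^{\frac32}$.

\begin{lemma}\label{LEM:shift}
We have $[B,S_h]=S_h(2ihL+ih^2)+E_h$, where
\begin{align}
\|E_h\|_{L^2_+\to H^{1/2}_+}+\|B\Pi_h\|_{L^2_+\to H^{1/2}_+}\les\big(1+\|v\|_{H^1}\big)\ta(h).
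\label{err}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{S1} and the first formula for $B$, we have $S_h^*BS_h=B^h$. Thus, the identity holds with $E_h=\Pi_hBS_h$. The operators $\dx^2$ and $T_{v_+'}$ do not lower frequencies, so
\[
E_h\psi=2\dx\Pi_h(ve^{ihx}\psi).
\]
On $\T$, the range of $\Pi_1$ consists of the constants. Hence, $E_1=0$, and $B\Pi_1=0$ by the last formula in \eqref{Lax0}.

On $\R$, the Fourier transform of $E_h\psi$ is supported in $[0,h]$ and bounded by $2h\|v\|_{L^2}\|\psi\|_{L^2}$. This gives the bound on $E_h$. If $\psi=\Pi_h\psi$, then
\[
B\psi=-i\psi''+2\Pi(v\psi')+2\Pi_h\big((\PP_{\le h}v_-')\psi\big).
\]
By Bernstein's inequality, $\|\psi'\|_{W^{1,\infty}}\les h^{\frac32}\|\psi\|_{L^2}$ and $\|\PP_{\le h}v_-'\|_{L^\infty}\les h^{\frac32}\|v\|_{L^2}$. This gives the bound on $B\Pi_h$.
\end{proof}

\subsection{Commutator estimates}\label{SUBSEC:comm}

Let $v_1$ and $v_2$ be smooth solutions to \eqref{FBO} on $[0,T]$ with forcing terms $f_1$ and $f_2$, both satisfying \eqref{hyp}. We attach the index $j=1,2$ to the operators associated with $v_j$. Define
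\[
W(t)=U_1(t,0)U_2(0,t),\qquad V=W-\Id,\qquad Z=L_1W-WL_2.
\]
The operator $W$ is unitary on $L^2_+$, is bounded on $H^{\pm\frac12}_+$, and satisfies
\begin{align}
\dt W=B_1W-WB_2,\qquad W(0)=\Id.
\label{W1}
\end{align}
We will use Duhamel's formula in the following form. If $\dt G=B_1G-GB_2^h+J$, then
\begin{align}
G(t)=U_1(t,0)G(0)U_2^h(0,t)+\int_0^tU_1(t,t')J(t')U^h_2(t',t)\,dt'.
\label{Duh}
\end{align}

The difference of the initial data contributes to $Z$ an operator that loses one derivative, while the difference of the forcing terms loses none. To treat them together, fix $M\ge1$ and let $Y$ be the space $H^{-\frac12}_+$ with the norm
\[
\|\psi\|_Y=\inf\big\{\|a\|_{H^{1/2}_+}+M\|b\|_{H^{-1/2}_+}:\psi=a+b\big\}.
\]
Then we have
\begin{align}
\|\psi\|_{H^{-1/2}}+\|\PP_{\le M}\psi\|_{H^{1/2}}\les\|\psi\|_Y\le\min\big(\|\psi\|_{H^{1/2}},M\|\psi\|_{H^{-1/2}}\big).
\label{Y1}
\end{align}
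An operator of norm at most $C$ on both $H^{\frac12}_+$ and $H^{-\frac12}_+$ has norm at most $C$ on $Y$. This applies to $U_j^h$, $W$, $S_\xi$, and $S_\xi^*$. Set
\[
\|G\|_*=\|G\|_{H^{1/2}_+\to Y}\qquad\text{and}\qquad y(t)=\int_0^t\|Z(t')\|_*\,dt'.
\]
The integrand is lower semicontinuous, and it is bounded by Lemma \ref{LEM:toep} and \eqref{Y1}.

In the rest of this section, implicit constants depend only on $T$, $R$, and $\kk$. In particular, they are independent of $M$ and $h$. The only exception is that terms written as $O(\ta(h))$ may also depend on $\|v_j\|_{L^\infty_TH^1}$. These terms will vanish in a limit.

\begin{lemma}\label{LEM:comm}
For $0\le t\le T$, $a\in H^4$, and $\phi\in H^3_+$, we have
\begin{align}
\|[T_a,W(t)]\|_*&\les y(t)\|a\|_{H^4},\label{C1}\\
\|V(t)\phi\|_Y&\les y(t)\|\phi\|_{H^3}.\label{C2}
\end{align}
\end{lemma}

\begin{proof}
$\bullet$ {\bf Step 1:} A single shift.

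Let $\G_h=[S_h,W]$, so that $\G_h(0)=0$. From \eqref{W1}, we have
\[
\dt\G_h=B_1\G_h-\G_hB_2-[B_1,S_h]W+W[B_2,S_h].
\]
Using Lemma \ref{LEM:shift} and the identity $S_hL_1W-WS_hL_2=S_hZ+\G_hL_2$, we obtain
\[
\dt\G_h=B_1\G_h-\G_hB_2^h-2ihS_hZ-E_{1,h}W+WE_{2,h}.
\]
Note that the unbounded term $-2ih\G_hL_2$ has been absorbed into $B_2^h$. By \eqref{Duh}, Lemma \ref{LEM:U}, and \eqref{err},
\begin{align}
\|\G_h(t)\|_*\les h\,y(t)+O(\ta(h)).
\label{C3}
\end{align}
Since $U_j(t,t')-\Id=\int_{t'}^tU_j(t,\tau)B_j(\tau)d\tau$, the bound \eqref{err} also gives
\begin{align}
\|V\Pi_h\|_*\le\big\|U_1(t,0)(U_2(0,t)-\Id)\Pi_h\big\|_*+\big\|(U_1(t,0)-\Id)\Pi_h\big\|_*=O(\ta(h)).
\label{C4}
\end{align}

\smallskip\noi
$\bullet$ {\bf Step 2:} General shifts.

Let $\xi\in\ft\M$ with $\xi>0$, and write $\xi=nh$. On $\T$, we take $h=1$ and $n=\xi$, so that $n\ta(h)=0$. On $\R$, we take $h=\xi/n$ and let $n\to\infty$, so that $n\ta(h)\to0$. From \eqref{C3} and
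\[
[S_\xi,W]=\sum_{k=0}^{n-1}S_{kh}\G_hS_{(n-1-k)h},
\]
we obtain
\begin{align}
\|[S_\xi,W]\|_*\les\jb{\xi}^2y(t).
\label{C5}
\end{align}
Next, \eqref{S1} gives $V-S_hVS_h^*=V\Pi_h-\G_hS_h^*$. Telescoping this identity and using $S_\xi^*\Pi_\xi=0$, we have
\[
V\Pi_\xi=\sum_{k=0}^{n-1}S_{kh}\big(V\Pi_h-\G_hS_h^*\big)S_{kh}^*\Pi_\xi.
\]
Recalling that $S_{kh}^*$ is a contraction on $H^{\frac12}_+$, we deduce from \eqref{C3} and \eqref{C4} that
\begin{align}
\|V\Pi_\xi\|_*\les\jb{\xi}^{\frac32}y(t).
\label{C6}
\end{align}
Lastly, \eqref{S1} gives
\[
[S_\xi^*,W]=-S_\xi^*[S_\xi,W]S_\xi^*+S_\xi^*V\Pi_\xi.
\]
Hence, by \eqref{C5} and \eqref{C6},
\begin{align}
\|[S_\xi^*,W]\|_*\les\jb{\xi}^{\frac52}y(t).
\label{C7}
\end{align}

\smallskip\noi
$\bullet$ {\bf Step 3:} Summation.

The bound \eqref{C1} follows from \eqref{S2}, \eqref{C5}, \eqref{C7}, and $\|\jb{\xi}^{\frac52}\ft a\|_{L^1}\les\|a\|_{H^4}$. For \eqref{C2}, write $\phi=\sum_{k\ge0}\phi_k$, where $\phi_0=\Pi_1\phi$ and $\phi_k=(\Pi_{2^k}-\Pi_{2^{k-1}})\phi$ for $k\ge1$. By \eqref{C6},
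\[
\|V\phi\|_Y\les y(t)\sum_{k\ge0}2^{\frac32k}\|\phi_k\|_{H^{1/2}}\les y(t)\|\phi\|_{H^3}.\qedhere
\]
\end{proof}

\subsection{Stability estimate}

We can now prove the main estimate of the paper.

\begin{proposition}\label{PROP:stab}
Let $v_1$ and $v_2$ be smooth solutions to \eqref{FBO} on $[0,T]$ with forcing terms $f_1$ and $f_2$, both satisfying \eqref{hyp}. Then, for any $M\ge1$ and $0\le t\le T$,
\begin{align}
\begin{split}
\|v_1(t)-v_2(t)\|_{H^{-3}}\le C(T,R,\kk)\Big(&M\|v_1(0)-v_2(0)\|_X+\|\PP_{>M}v_1(t)\|_{H^{-1/2}}\\
&+\int_0^t\|f_1(t')-f_2(t')\|_{H^4}\,dt'\Big).
\end{split}
\label{stab}
\end{align}
\end{proposition}

\begin{proof}
We keep the notation of Subsection \ref{SUBSEC:comm} and set
\[
d(t)=M\|v_1(0)-v_2(0)\|_X+\int_0^t\|f_1-f_2\|_{H^4}\,dt'.
\]
Both $d$ and $y$ are non-decreasing. From \eqref{Lax1} and \eqref{W1}, we have
\[
\dt Z=B_1Z-ZB_2+T_{f_1-f_2}W+[T_{f_2},W],\qquad Z(0)=T_{v_1(0)-v_2(0)}.
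\]
Lemma \ref{LEM:toep} and \eqref{Y1} give $\|Z(0)\|_*\les d(0)$. Also, $\|T_a\|_{H^{1/2}_+\to H^{1/2}_+}\les\|a\|_{H^1}$. Hence, by \eqref{Duh} and \eqref{C1},
\[
\|Z(t)\|_*\les d(t)+\int_0^t\|f_2(t')\|_{H^4}\,y(t')\,dt'\les d(t)+y(t).
\]
Integrating in time and applying Gronwall's inequality, we obtain
\begin{align}
y(t)\les d(t).
\label{st1}
\end{align}

Next, let $r=\Pi v_1-W\Pi v_2$. By \eqref{Lax1} and \eqref{W1},
\[
\dt r=B_1r+\Pi(f_1-f_2)-V\Pi f_2,\qquad r(0)=\Pi(v_1(0)-v_2(0)).
\]
Lemma \ref{LEM:U}, \eqref{Y1}, \eqref{C2}, and \eqref{st1} then give
\begin{align}
\|r(t)\|_{H^{-1/2}}\les d(t)+y(t)\|f_2\|_{L^1_TH^3}\les d(t).
\label{st2}
\end{align}

Let $\phi\in H^\infty_+$ with $\|\phi\|_{H^3}\le1$. Since $W$ is unitary, we have
\[
\jb{\Pi(v_1-v_2),\phi}=\jb{r,W\phi}-\jb{\Pi v_1,V\phi}.
\]
The first term is $O(d(t))$ by \eqref{st2} and the boundedness of $W$ on $H^{\frac12}_+$. We split the second term at frequency $M$. By \eqref{hyp}, we have $\|v_1\|_{H^{-1/2}}\les1$. Thus, \eqref{Y1}, \eqref{C2}, and \eqref{st1} yield
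\begin{align*}
|\jb{\Pi v_1,V\phi}|&\les\|v_1\|_{H^{-1/2}}\|V\phi\|_Y+\|\PP_{>M}v_1\|_{H^{-1/2}}\|V\phi\|_{H^{1/2}}\\
&\les d(t)+\|\PP_{>M}v_1\|_{H^{-1/2}}.
\end{align*}
Taking the supremum over $\phi$ and recalling that $v_1-v_2$ is real-valued, we obtain \eqref{stab}.
\end{proof}

\section{Well-posedness of ILW down to the endpoint}\label{SEC:4}

In this section, we prove Theorem \ref{THM:1}. Fix $\X$ as in \eqref{adm}, $\dl_0>0$, and a set $K\subset H^\infty(\M)$ that is precompact in $\X$. Define
\[
K^*=\big\{\Phi_\dl(u_0)(t):u_0\in K,\ t\in\R,\ \dl_0\le\dl\le\infty\big\}
\]
and
\[
\omega(M)=\sup_{g\in K^*}\|\PP_{>M}g\|_\X.
\]

\subsection{A priori estimates for smooth solutions}

For $\X=H^s$, the next lemma is essentially \cite[Theorem 1.1]{HKV}. The same argument reaches the endpoint.

\begin{lemma}\label{LEM:equi}
The set $K^*$ is bounded in $\X$, and
\[
\lim_{\kk\to\infty}\sup_{g\in K^*}A_\kk(g)=0,\qquad\lim_{M\to\infty}\omega(M)=0.
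\]
\end{lemma}

\begin{proof}
By Dini's theorem, $A_\kk\to0$ uniformly on $K$. Hence, there is $\kk_0\ge\max(2,\dl_0^{-1})$ such that \eqref{HKV} holds for all $\kk\ge\kk_0$, all $\dl\ge\dl_0$, and all data in $K$. This proves the first limit.

Write $\|g\|_\X^2=\int w|\ft g|^2d\xi$. For $\kk\ge2$, define
\[
w_\kk(\xi)=
\begin{cases}
F_\kk(\xi),&\text{if }\X=X,\\[1mm]
\int_\kk^\infty F_\ld(\xi)(\log\ld)^{2\g-2}\ld^{-1}d\ld,&\text{if }\X=H^{-\frac12,\g},\ \g>\frac12,\\[1mm]
\int_\kk^\infty F_\ld(\xi)\ld^{2s}d\ld,&\text{if }\X=H^s.
\end{cases}
\]
Uniformly in $\kk\ge2$, we have
\[
w_\kk(\xi)\les w(\xi)\quad\text{for all }\xi,\qquad w_\kk(\xi)\ges w(\xi)\quad\text{for }|\xi|\ge\kk^4.
\]
This is clear in the first case. In the other two cases, the upper bound follows by splitting the integral at $\ld=|\xi|$. For the lower bound, restrict the integral to $[|\xi|^{\frac14},|\xi|^{\frac12}]$ and to $[|\xi|,2|\xi|]$, respectively. Therefore, \eqref{HKV} gives
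\[
\omega(\kk^4)^2\les\sup_{g\in K^*}\int w_\kk|\ft g|^2d\xi\le C_0\sup_{g\in K}\int w_\kk|\ft g|^2d\xi,\qquad\kk\ge\kk_0.
\]
Since $w_\kk$ decreases to $0$ pointwise, the right-hand side tends to $0$ by dominated convergence and Dini's theorem. Finally, the frequencies $|\xi|\le\kk_0^4$ are controlled by $A_{\kk_0}$, so $K^*$ is bounded in $\X$.
\end{proof}

\subsection{Difference estimates}

Recall the translated solution $\Psi_\dl$ from \eqref{gal}.

\begin{proposition}\label{PROP:diff}
Given $T>0$, there is $C=C(K,\dl_0,T)$ such that
\begin{align}
\|\Psi_\dl(g_1)-\Psi_\dl(g_2)\|_{C_TH^{-3}}&\le C\big(M\|g_1-g_2\|_\X+\omega(M)\big),\label{D1}\\
\|\Psi_\dl(g_1)-\Phi_\infty(g_1)\|_{C_TH^{-3}}&\le C\dl^{-2}\label{D2}
\end{align}
for any $g_1,g_2\in K$, $\dl_0\le\dl\le\infty$, and $M\ge1$.
\end{proposition}

\begin{proof}
All our norms are translation invariant. By Lemmas \ref{LEM:equi} and \ref{LEM:smooth}, we can therefore choose $\kk$ and $R$ such that \eqref{hyp} holds for $v=\Psi_\dl(g)$ and $f=\Qdl\dx v$, for all $g\in K$ and $\dl_0\le\dl\le\infty$.

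For $v_j=\Psi_\dl(g_j)$, Lemma \ref{LEM:smooth} gives $\|f_1-f_2\|_{H^4}\les\|v_1-v_2\|_{H^{-3}}$. Hence, \eqref{D1} follows from \eqref{stab} and Gronwall's inequality.

For $v_1=\Psi_\dl(g_1)$ and $v_2=\Phi_\infty(g_1)$, we have $f_2=0$ and $\|f_1\|_{H^4}\les\dl^{-2}$. The initial data coincide, so \eqref{D2} follows by letting $M\to\infty$ in \eqref{stab}.
\end{proof}

To return to the norm of $\X$, we note that, for any translates $a_1,a_2$ of elements of $K^*$ and any $\Lambda\ge1$,
\begin{align}
\|a_1-a_2\|_\X\les\Lambda^3\|a_1-a_2\|_{H^{-3}}+\omega(\Lambda).
\label{D3}
\end{align}

\subsection{Well-posedness}

Fix $0<\dl\le\infty$, $T>0$, and $u_0\in\X$. Let $g_n\in H^\infty$ converge to $u_0$ in $\X$, and take $K=\{g_n\}$ and $\dl_0=\min(\dl,1)$. By \eqref{D1} and \eqref{D3},
\[
\limsup_{n,k\to\infty}\|\Phi_\dl(g_n)-\Phi_\dl(g_k)\|_{C_T\X}\les\Lambda^3\omega(M)+\omega(\Lambda).
\]
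Letting first $M\to\infty$ and then $\Lambda\to\infty$, we see that $\{\Phi_\dl(g_n)\}$ is Cauchy in $C_T\X$. Interlacing two approximating sequences shows that the limit depends only on $u_0$. We denote it by $\Phi_\dl(u_0)$. It is bounded in $\X$ uniformly in time by Lemma \ref{LEM:equi}.

To prove continuity, let $u_{0,n}\to u_0$ in $\X$. Choose $g_n\in H^\infty$ such that
\[
\|g_n-u_{0,n}\|_\X+\|\Phi_\dl(g_n)-\Phi_\dl(u_{0,n})\|_{C_T\X}\le\tfrac1n.
\]
Then $g_n\to u_0$, so $\Phi_\dl(g_n)\to\Phi_\dl(u_0)$, and hence $\Phi_\dl(u_{0,n})\to\Phi_\dl(u_0)$ in $C_T\X$. The extension is unique since $H^\infty$ is dense in $\X$. This proves Theorem \ref{THM:1}.

\section{Deep-water limit of ILW}\label{SEC:5}

In this section, we prove Theorem \ref{THM:2}. We extend $\Psi_\dl$ to $\X$ by \eqref{gal} and fix $T>0$.

\medskip\noi
$\bullet$ {\bf Part 1:} Convergence in $\X$.

Let $1\le\dl_n\to\infty$, and let $u=\Phi_\infty(u_0)$. By Theorem \ref{THM:1}, we can choose $g_n\in H^\infty$ such that
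\[
\|g_n-u_{0,\dl_n}\|_\X+\|\Psi_{\dl_n}(g_n)-\Psi_{\dl_n}(u_{0,\dl_n})\|_{C_T\X}\le\tfrac1n.
\]
Then $g_n\to u_0$ in $\X$, so $K=\{g_n\}$ is precompact. By \eqref{D2} and \eqref{D3},
\[
\|\Psi_{\dl_n}(g_n)-\Phi_\infty(g_n)\|_{C_T\X}\les\Lambda^3\dl_n^{-2}+\omega(\Lambda)
\]
for any $\Lambda\ge1$, so the left-hand side tends to $0$. Moreover, $\Phi_\infty(g_n)\to u$ by Theorem \ref{THM:1}. Hence, $\Psi_{\dl_n}(u_{0,\dl_n})\to u$ in $C_T\X$. Undoing the translation, we have
\[
\|\Phi_{\dl_n}(u_{0,\dl_n})-u\|_{C_T\X}\le\|\Psi_{\dl_n}(u_{0,\dl_n})-u\|_{C_T\X}+\sup_{0\le t\le T}\|u(t,\cdot-\dl_n^{-1}t)-u(t)\|_\X.
\]
The last term tends to $0$ because $u([0,T])$ is compact in $\X$.

\medskip\noi
$\bullet$ {\bf Part 2:} The rate.

Let $u_0\in X$. Applying \eqref{D2} with $\X=X$, $\dl_0=1$, and $K=\{\PP_{\le n}u_0\}_{n\ge1}$, and letting $n\to\infty$, we obtain
\[
\sup_{0\le t\le T}\|u_\dl(t)-u(t,\cdot-\dl^{-1}t)\|_{H^{-3}}\le C(u_0,T)\dl^{-2}.
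\]
Since $|e^{-iz}-1+iz|\le z^2$ for real $z$, we also have
\[
\|u(t,\cdot-\dl^{-1}t)-u(t)+\dl^{-1}t\,\dx u(t)\|_{H^{-3}}\le\dl^{-2}t^2\|u(t)\|_{H^{-1}}.
\]
This gives \eqref{rate} and completes the proof of Theorem \ref{THM:2}.

\section{Ill-posedness beyond the endpoint}\label{SEC:6}

In this section, we prove Theorem \ref{THM:3}. We use the functions $m_\kk=(L+\kk)^{-1}v_+$ from \cite{KLV}. For our data, they have non-zero limits at time $0$. If the solutions tended to $0$, these limits would evolve linearly, with a velocity depending on $\kk$. We will see that this is incompatible with the unitarity of $U$.

\subsection{Initial data}

For $N\ge2$, define $\phi_N$ by
\[
\ft\phi_N(\xi)=-\sqrt{2\pi}\,\eps\,e^{-|\xi|/N},\qquad\text{where}\quad\eps^{-1}=\eps_N^{-1}=\int_{\xi\ge0}\frac{e^{-2\xi/N}}{\xi+1}\,d\xi\sim\log N.
\]
Then $\phi_N\in H^\infty$ is real-valued, $\|\ft\phi_N\|_{L^\infty}\to0$, and $\|\phi_N\|_X^2\les\eps^2\log^2N\sim1$. These two bounds imply that $\phi_N\to0$ in $H^{-\frac12,\g}$ for $\g<\frac12$, and in $H^s$ for $s\le-\frac12$. Since $\Phi_\dl(0)=0$, the last assertion of Theorem \ref{THM:3} follows from \eqref{ill}. For the deep-water limit, take $u_{0,\dl}=\phi_N$ with $N=\lceil\dl\rceil+1$. It remains to prove \eqref{ill}.

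\begin{lemma}\label{LEM:data}
Fix $\kk>1$ and let $L_N=D+T_{\phi_N}$. For large $N$, the operator $L_N+\kk$ is positive and invertible. As $N\to\infty$, the functions $(L_N+\kk)^{-1}\Pi\phi_N$ converge in $L^2_+$ to the function $\mu_\kk$ given by
\[
\ft\mu_\kk(\xi)=-\frac{\sqrt{2\pi}}{b_\kk(\xi+\kk)},\quad\xi\ge0,\qquad b_\kk=\int_{\xi\ge0}\Big(\frac1{\xi+1}-\frac1{\xi+\kk}\Big)d\xi>0.
\]
\end{lemma}

\begin{proof}
Define $\chi\in L^2_+$ by $\ft\chi(\xi)=e^{-\xi/N}$ for $\xi\ge0$, so that $\Pi\phi_N=-\sqrt{2\pi}\,\eps\chi$. In Fourier variables, $T_{\phi_N}$ has the kernel $-\eps e^{-|\xi-\eta|/N}$. Hence,
\[
L_N+\kk=G-\eps\jb{\,\cdot\,,\chi}\chi,\qquad G=D+\kk-\eps J,
\]
where $J$ has the symmetric kernel $k(\xi,\eta)=e^{-|\xi-\eta|/N}-e^{-(\xi+\eta)/N}$. Since $\xi+\eta=|\xi-\eta|+2\min(\xi,\eta)$, we have
\begin{align}
0\le k(\xi,\eta)\le\frac{2\sqrt{\xi\eta}}Ne^{-|\xi-\eta|/N}.
\label{I1}
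\end{align}

Let $R_\kk=(D+\kk)^{-1}$. By \eqref{I1} and Schur's test, $R_\kk^{1/2}JR_\kk^{1/2}$ is bounded on $L^2_+$ uniformly in $N$. Thus, $G\ge\frac12(D+\kk)$ for large $N$. By \eqref{I1} and $|\xi-\eta|+\eta\ge\frac12(\xi+\eta)$, we also have
\[
\big|\ft{JR_\kk\chi}(\xi)\big|\le\frac{2\sqrt\xi}Ne^{-\frac\xi{2N}}\int_{\eta\ge0}\frac{e^{-\frac\eta{2N}}}{\sqrt{\eta+\kk}}\,d\eta\les\sqrt{\frac\xi N}\,e^{-\frac\xi{2N}},
\]
so that $\|R_\kk^{1/2}JR_\kk\chi\|_{L^2}\les1$. It follows that $\zeta:=G^{-1}\chi-R_\kk\chi=\eps G^{-1}JR_\kk\chi$ satisfies $\|R_\kk^{-1/2}\zeta\|_{L^2}\les\eps$. Since $\|R_\kk^{1/2}\chi\|_{L^2}^2\le\eps^{-1}$, we get $|\jb{\zeta,\chi}|\les\eps^{\frac12}$. Therefore,
\[
b_{\kk,N}:=\eps^{-1}-\jb{G^{-1}\chi,\chi}=\int_{\xi\ge0}\Big(\frac1{\xi+1}-\frac1{\xi+\kk}\Big)e^{-2\xi/N}d\xi+O(\eps^{\frac12})\longrightarrow b_\kk.
\]

By the Cauchy-Schwarz inequality, $|\jb{\psi,\chi}|^2\le\jb{G^{-1}\chi,\chi}\jb{G\psi,\psi}$. Hence, $L_N+\kk\ge\eps b_{\kk,N}G$, which is positive and invertible for large $N$. Finally, $(L_N+\kk)G^{-1}\chi=\eps b_{\kk,N}\chi$, and so
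\[
(L_N+\kk)^{-1}\Pi\phi_N=-\frac{\sqrt{2\pi}}{b_{\kk,N}}(R_\kk\chi+\zeta)\longrightarrow\mu_\kk\quad\text{in }L^2_+.\qedhere
\]
\end{proof}

\subsection{Failure of convergence}

Suppose that \eqref{ill} is false. Then there are $\dl_N\in[\dl_0,\infty]$ such that, along a subsequence, $v=\Psi_{\dl_N}(\phi_N)$ tends to $0$ in $L^1_TH^\sigma$. We suppress the dependence on $N$ and take all limits along this subsequence. By Lemma \ref{LEM:smooth}, $f=\mathcal Q_{\dl_N}\dx v$ tends to $0$ in $L^1_TH^4$.

For large $N$, Lemma \ref{LEM:data} gives $L(0)\ge-2$. By \eqref{Lax2} and the unitarity of $U$, we then have $L(t)\ge-3$ on $[0,T]$. Thus, for $\kk\in\{4,5\}$, the resolvent $(L(t)+\kk)^{-1}$ has norm at most one on $L^2_+$. The function
\[
m_\kk=(L+\kk)^{-1}v_+
\]
belongs to $C^1([0,T];H^\infty_+)$ by elliptic regularity. Differentiating $(L+\kk)m_\kk=v_+$ and using \eqref{Lax1}, we obtain
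\begin{align}
\dt m_\kk=Bm_\kk+\rho_\kk,\qquad\rho_\kk=(L+\kk)^{-1}(f_+-T_fm_\kk).
\label{I2}
\end{align}
Since $\|\rho_\kk\|_{L^2}\les\|f\|_{H^4}(1+\|m_\kk\|_{L^2})$, Gronwall's inequality and Lemma \ref{LEM:data} show that $m_\kk$ is bounded in $C_TL^2$, and hence that $\rho_\kk\to0$ in $L^1_TL^2$. Consequently, $m_\kk(t)-U(t,0)m_\kk(0)\to0$ in $L^2$. Since $U$ is unitary, we obtain
\begin{align}
\jb{m_\kk(t),m_{\kk'}(t)}\longrightarrow\jb{\mu_\kk,\mu_{\kk'}},\qquad\kk,\kk'\in\{4,5\},\quad0\le t\le T.
\label{I3}
\end{align}

On the other hand, substituting $T_vm_\kk=v_+-(D+\kk)m_\kk$ into the second formula for $B$ in \eqref{Lax0}, we can write \eqref{I2} as
\[
\dt m_\kk=(i\dx^2-2\kk\dx)m_\kk+2v_+'(1-m_\kk)+\rho_\kk.
\]
Both $v_+'$ and $m_\kk$ have only non-negative frequencies. Hence, for each fixed integer $\ld\ge1$,
\[
\|\Pi_\ld(v_+'(1-m_\kk))\|_{L^2}\le\|\Pi_\ld v_+'\|_{L^2}+\|\Pi_\ld v_+'\|_{L^\infty}\|m_\kk\|_{L^2}\les_{\ld,\sigma}\|v\|_{H^\sigma},
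\]
which tends to $0$ in $L^1([0,T])$. By Duhamel's formula, $m_\kk(t)$ therefore converges weakly in $L^2_+$ to $e^{t(i\dx^2-2\kk\dx)}\mu_\kk$. By \eqref{I3} with $\kk'=\kk$, the norms converge to the norm of this limit, so the convergence is strong. We may thus pass to the limit in \eqref{I3} with $(\kk,\kk')=(4,5)$. This yields
\[
\int_{\xi\ge0}\frac{e^{2it\xi}}{(\xi+4)(\xi+5)}\,d\xi=\int_{\xi\ge0}\frac{d\xi}{(\xi+4)(\xi+5)},\qquad0\le t\le T.
\]
For $0<t<\pi$, the real part of the left-hand side is strictly smaller than the right-hand side, on both $\ft\M=\R$ and $\ft\M=\Z$. This contradiction proves \eqref{ill} and completes the proof of Theorem \ref{THM:3}.

\end{document}
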